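\documentclass{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\n}{{\mathfrak n}}
\newcommand{\Sym}{{\mathfrak S}}
\newcommand{\cx}{{\mathbb C}}
\newcommand{\oA}{{\mathbb A}}
\newcommand{\oP}{{\mathbb P}}
\newcommand{\oN}{{\mathbb N}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
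\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Kac-Moody monopoles and Moore-Tachikawa varieties]
{On Kac-Moody monopoles, Coulomb branches and the Moore-Tachikawa varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J42, 14D21, 17B67, 53D17}

\begin{abstract}
Based rational curves in the flag scheme of a Kac-Moody algebra are the algebraic
analogue of Euclidean monopoles. For every symmetrisable algebra we show that their
moduli spaces are symplectic, and we prove the flatness conjecture of Braverman,
Finkelberg and Gaitsgory. We deduce that the Coulomb branch of any quiver without
loops is the affine closure of a space of such curves. This gives a monopole
description of the genus zero Moore-Tachikawa varieties of type $A$.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

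Let $k\geq 2$, and let $W^b_k$ be the symplectic variety which the field theory of
Moore and Tachikawa \cite{MT} assigns to $GL(k,\cx)$ and a sphere with $b\geq 1$
holes. It is the affine closure of a manifold $U^b_k$ constructed by Ginzburg and
Kazhdan \cite{GK} and by Bielawski \cite{Bie} (see also \cite{CM}). Bielawski found
$U^b_k$ inside a Hilbert scheme of points. He also observed that $W^1_k$ and $W^2_k$
are spaces of based rational maps, hence of Euclidean monopoles, and asked for a
description of $W^3_k$ of the same kind \cite[Remark 3.3]{Bie}.
\par
This question is part of a much wider one. The variety $W^b_k$ is the Coulomb branch
of a star-shaped quiver \cite{BFN3}. For a Dynkin quiver the Coulomb branch is a
space of based maps from $\oP^1$ to a flag manifold \cite{BFN2}, that is, a moduli
space of monopoles \cite{Jar}. For a general quiver it is expected to play the same
role for the corresponding Kac-Moody algebra $\g$ (see \cite[Remark 3.26]{BFN2},
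\cite[\S 5.4]{FKM}, \cite[\S 1.2]{Dong}), and it is routinely used as a definition of
the geometric objects attached to $\g$ \cite{MW}.
\par
The moduli spaces in question do exist. Braverman, Finkelberg and Gaitsgory
\cite{BFG} showed that the based maps of degree $\bk$ from $\oP^1$ to Kashiwara's
flag scheme of $\g$ form a smooth finite-dimensional variety $Z^\bk$, with a
projection $\pi$ to a space of coloured divisors. They conjectured that $\pi$ is flat
\cite[Conjecture 2.27]{BFG}, and proved this for $\g$ of finite or affine type. In
indefinite type both the conjecture and the comparison with Coulomb branches have,
to our knowledge, remained open. The star which produces $W^3_k$ is indefinite as
soon as $k\geq 4$.

\medskip

We prove the following.
\begin{itemize}
\item[(A)] For every symmetrisable Kac-Moody algebra, $Z^\bk$ has a natural
symplectic form, and $\pi$ is flat with Lagrangian fibres (Theorem \ref{flat}).

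\vspace{1mm}

\item[(B)] For every quiver without loops, the Coulomb branch with dimension vector
$\bk$ and no framing is $\Spec\cx[Z^\bk]$. It contains $Z^\bk$ as an open symplectic
subvariety whose complement has codimension at least two (Theorem \ref{coulomb}).
Framed quivers are described similarly (Corollary \ref{framed}).

\vspace{1mm}

\item[(C)] $W^b_k$ is the affine closure of the space of full based maps of degree
$k$ from $\oP^1$ to the Grassmannian of a star-shaped Kac-Moody algebra. The
Hilbert scheme of \cite{Bie} records the principal parts of these maps
(Theorem \ref{star}).
\end{itemize}

\medskip

In \S 2 we write the rational $r$-matrix bracket in Pl\"ucker coordinates, where all
infinite sums terminate, and obtain a regular bivector field on $Z^\bk$. On an open
subset its inverse is $\sum dw_r\wedge\theta_r$, where the $w_r$ are the points of
the divisor and the $\theta_r$ are logarithmic $1$-forms. Logarithmic forms have at
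most simple poles on every birational model. This gives both the nondegeneracy of the
bivector and the isotropy of the fibres, without any compactification of $Z^\bk$.
In \S 3 flatness reduces (B) to a computation with two points, and in \S 4 we
prove (C).

\medskip

{\em Remark 1.} In finite type the symplectic form and the brackets
\eqref{brackets} are due to Finkelberg, Kuznetsov, Markarian and Mirkovi\'c
\cite{FKMM}, who generalised the form of Atiyah and Hitchin \cite{AH}. Formula
\eqref{rmatrix} is a version of Sklyanin's bracket. Testing isotropy on an
exceptional divisor is a familiar device in the theory of symplectic singularities
\cite{Kal}. Related dimension estimates for Kac-Moody groups, concerning sets of
segments in a hovel, are given in \cite{GR}; for the role of based maps in the
Kac-Moody Satake equivalence see \cite{BV}.
\par
{\em Remark 2.} Identifying a Coulomb branch by a comparison in codimension one is
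the method of Braverman, Finkelberg and Nakajima \cite{BFN1}, who apply it to Dynkin
and affine quivers in \cite[\S 3]{BFN2}. What is new in (A) and (B) is the
indefinite case. Our proof of (C) also recovers the identification of $W^b_k$ with a
Coulomb branch, which is theirs \cite{BFN3}; another proof is in \cite{GW}.
\par
{\em Remark 3.} For infinite-dimensional $\g$ we use ``monopole'' only as a name for
a based rational map. Nothing is claimed about the Bogomolny equations. All varieties
and functions are algebraic.

\section{A symplectic form on $Z^\bk$}

Let $\g=\n_-\oplus\h\oplus\n_+$ be a symmetrisable Kac-Moody algebra, with Chevalley
generators $e_i,f_i,h_i$ and simple roots $\alpha_i$, $i\in I$. Fix a nondegenerate
invariant form with $(\alpha_i,\alpha_i)=2d_i>0$, and weights $\lambda_i$ with
$\lambda_i(h_j)=\delta_{ij}$. Let $V_i$ be the irreducible module with a highest
weight vector $v_i$ of weight $\lambda_i$. We write $\hat V_i$ for the product of its
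weight spaces, $V_i^\ast$ for the sum of their duals, and $v_i^\ast\in V_i^\ast$ for
the coefficient of $v_i$. Let $N$ be the prounipotent group whose Lie algebra is the
completion $\hat\n_-$ of $\n_-$.
\par
The flag scheme $\sB$ is a closed subscheme of $\prod\oP(\hat V_i)$; see \cite{Kas}
and \cite[\S 2]{BFG}. It is invariant under $N$, under the maximal torus and under
the copies of $SL(2,\cx)$ attached to simple roots. In particular
$\hat\g=\hat\n_-\oplus\h\oplus\n_+$ acts on $\sB$ by vector fields. The open subset
where no $v_i^\ast$ vanishes is the free $N$-orbit of the point $o=([v_i])$, and its
translates by the Weyl group cover $\sB$.
\par
Let $\{x_p\}$, $\{x^p\}$ be dual bases of $\g$ consisting of weight vectors, and set
$$\Omega_{ij}=\sum_p x_p\otimes x^p-(\lambda_i,\lambda_j).$$
This operator on $V_i\otimes V_j$ commutes with $\g$ \cite[Ch.\ 2]{Kac} and kills
$v_i\otimes v_j$. It preserves the weight spaces, which are finite-dimensional, and
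so it acts on their product. It follows that
\begin{equation}
\Omega_{ij}(a_i\otimes a_j)=0\quad\text{for every point $([a_i])_{i\in I}$ of $\sB$.}
\label{plucker}
\end{equation}

\medskip

Let $\bk=(k_i)\in\oN^I$ and $n=\sum k_i$. A morphism $\phi:\oP^1\to\sB$ of degree
$\bk$ with $\phi(\infty)=o$ is given by unique $\hat V_i$-valued polynomials
$F_i(z)$, without zeros, with leading terms $z^{k_i}v_i$. We write
$$F_i(z)=Q_i(z)\,v_i+P_i(z)\,f_iv_i+(\text{vectors of lower weight}).$$
Let $Z^\bk$ be the scheme of these based maps and $\oA^\bk\simeq\cx^n$ the space of
tuples of monic polynomials of degrees $k_i$, viewed as divisors coloured by $I$. The
projection $\pi:Z^\bk\to\oA^\bk$ sends $\phi$ to $(Q_i)$. Away from $\pi(\phi)$ we
have $\phi(z)=\gamma(z)o$, where $\gamma(z)\in N$ and $\gamma(\infty)=1$. The
function $P_i/Q_i$ is the image of $\gamma$ under the homomorphism $N\to\cx$,
$g\mapsto v_i^\ast(e_igv_i)$.
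\par
We take two facts from \cite[\S\S 1, 2 and Appendix]{BFG} (finiteness is a theorem
of Joseph).
\begin{itemize}
\item[(a)] $Z^\bk$ is smooth and of finite type. It is open in the affine scheme of
based quasi-maps, which is closed in the space of all tuples $(F_i)$ with the given
leading terms.

\vspace{1mm}

\item[(b)] Let $\bk=\bk'+\bk''$. Over the subset of $\oA^{\bk'}\times\oA^{\bk''}$
formed by pairs of divisors with disjoint supports, the pullback of $Z^\bk$ is
isomorphic to $Z^{\bk'}\times Z^{\bk''}$. Here $\gamma$ corresponds to the pair
$(\gamma',\gamma'')$ such that $\gamma(\gamma')^{-1}$ is regular near the first
divisor and $\gamma(\gamma'')^{-1}$ is regular near the second.
\end{itemize}
Observe that (b) preserves the principal parts of the $P_i/Q_i$.
\par
Based maps can be produced as follows. Let $R$ be a commutative $\cx$-algebra and
$Q\in R[z]$ a monic polynomial. The ring $R[z,Q^{-1}]$ is the direct sum of $R[z]$
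and the fractions vanishing at infinity. By induction on the height of roots, every
$g\in N(R[z,Q^{-1}])$ has a unique factorisation
\begin{equation}
g=g_+\gamma,\qquad g_+\in N(R[z]),\quad \gamma(\infty)=1.\label{birkhoff}
\end{equation}
If $g(z)o$ extends to the whole affine line, then $\gamma(z)o$ is a based map.
\par
If $k_j=0$, then $\gamma(z)$ fixes $v_j$. Hence $\gamma$ takes values in the subgroup
of $N$ attached to the subdiagram $\{i;\,k_i\neq0\}$. For example, if only one
colour $i$ occurs, then $Z^\bk$ is the variety of coprime pairs $(P_i,Q_i)$.
\par
Let $\Sigma$ be a set with $k_i$ elements of colour $i$ for each $i$, and $\Sym$ the
group of its permutations which preserve colours. For $r\in\Sigma$ of colour $i$ we
write $\alpha_r=\alpha_i$ and $d_r=d_i$. Let $w_r$, $r\in\Sigma$, be the roots of
the $Q_i$, and let $Z_\circ\subset Z^\bk$ be the open subset where all $n$ of them
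are distinct. On $Z_\circ$ let $y_r$ be the residue of $P_i/Q_i$ at $w_r$. By (b),
$$Z_\circ\simeq\bigl\{(w_r,y_r)\in(\cx\times\cx^\ast)^\Sigma\,;\;
w_r\neq w_s\text{ for }r\neq s\bigr\}/\Sym.$$
The next lemma is known (cf.\ \cite[\S 2]{BFG}), but its proof is short.

\begin{lemma} $Z_\circ$ is dense. Thus $Z^\bk$ is irreducible of dimension $2n$.
\label{dense}
\end{lemma}
\begin{proof}
We use induction on $n$, and may assume that $n\geq2$. Let $K$ be a connected
component which misses $Z_\circ$. By (b) and induction, every divisor in $\pi(K)$ is
supported at a single point. The group $\exp(te_i)$ preserves $K$. It replaces $Q_i$
by $Q_i+tP_i$ and fixes the other $Q_j$. Since the curve
$c\mapsto\bigl((z-c)^{k_j}\bigr)_j$ in $\oA^\bk$ contains no line in such a
direction, all $P_i$ vanish on $K$. Differentiating along the vector fields $e_j$, we
get $v_i^\ast(e_ie_{j_1}\cdots e_{j_m}F_i)=0$ on $K$ for all $m\geq0$. As $V_i$ is
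irreducible, $F_i=Q_iv_i$. This has a zero if $k_i>0$, which is a contradiction.
\end{proof}

We now consider the bracket
\begin{equation}
\bigl\{\eta(F_i(z)),\,\xi(F_j(u))\bigr\}=
\frac{(\eta\otimes\xi)\,\Omega_{ij}\bigl(F_i(z)\otimes F_j(u)\bigr)}{z-u},
\qquad \eta\in V_i^\ast,\enskip\xi\in V_j^\ast.\label{rmatrix}
\end{equation}
The numerator is a finite sum, and by \eqref{plucker} it vanishes for $z=u$. The
right-hand side is therefore a polynomial in $z$ and $u$ with coefficients in
$\cx[Z^\bk]$. It changes sign when $(i,\eta,z)$ and $(j,\xi,u)$ are interchanged.

\begin{proposition} Formula \eqref{rmatrix} defines a regular bivector field $\Pi$ on
$Z^\bk$.\label{bivector}
\end{proposition}
\begin{proof}
Fix $\phi\in Z^\bk$, $\xi\in V_j^\ast$ and $u\in\cx$, and put
$$X=\sum_p\xi\bigl(x^pF_j(u)\bigr)\,x_p,\qquad
c_i=(\lambda_i,\lambda_j)\,\xi(F_j(u)).$$
We have $\xi\circ x^p=0$ for all but finitely many $x^p\in\n_-$, so that
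$X\in\hat\g$. Contracting \eqref{plucker} with $\xi$ gives $XF_i(u)=c_iF_i(u)$ for
every $i$. In other words, the vector field $X$ on $\sB$ vanishes at $\phi(u)$. Hence
$X(\phi(z))/(z-u)$ is a regular section of $\phi^\ast T\sB$ which vanishes at
infinity, i.e.\ a tangent vector to $Z^\bk$ at $\phi$. The derivative of $F_i$ along
it is
$$\frac{(X-c_i)F_i(z)}{z-u}.$$
Indeed, the derivative and this expression are polynomials of degree less than $k_i$
which define the same section of $\phi^\ast T\oP(\hat V_i)$. Since $F_i$ has no
zeros, their difference is a polynomial multiple of $F_i$, and so it is zero.
\par
Thus the value of \eqref{rmatrix} at $\phi$ is the derivative of the first argument
along a tangent vector. It depends only on the differential of the first argument at
$\phi$ and, by skew-symmetry, only on the differential of the second. By (a) these
differentials span $T^\ast_\phi Z^\bk$, so we obtain a bivector at every point.
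Locally $2n$ of the differentials form a frame, and in this frame the coefficients of
$\Pi$ are regular functions.
\end{proof}

\begin{lemma} On $Z_\circ$ we have $\{w_r,w_s\}=0$ and
\begin{equation}
\{w_r,y_s\}=\delta_{rs}d_ry_r,\qquad
\{y_r,y_s\}=\frac{(\alpha_r,\alpha_s)}{w_r-w_s}\,y_ry_s\quad(r\neq s).
\label{brackets}
\end{equation}
\end{lemma}
\begin{proof}
The vectors $v_i\otimes v_j$, $f_iv_i\otimes f_iv_i$ and, for $i\neq j$,
$v_i\otimes f_jv_j$ span their weight spaces and lie in the submodule generated by
the highest weight vector. Hence the brackets $\{Q_i(z),Q_j(u)\}$,
$\{P_i(z),P_i(u)\}$ and, for $i\neq j$, $\{Q_i(z),P_j(u)\}$ vanish. Next,
$\Omega_{ii}(v_i\otimes f_iv_i)=d_i(f_iv_i\otimes v_i-v_i\otimes f_iv_i)$, which
gives
$$\{Q_i(z),P_i(u)\}=d_i\,\frac{P_i(z)Q_i(u)-Q_i(z)P_i(u)}{z-u}.$$
For $r$ of colour $i$ put $p_r=P_i(w_r)=y_rQ_i'(w_r)$. Setting $z=w_r$ we get
$\{w_r,P_i(u)\}=d_iy_rQ_i(u)/(u-w_r)$. It follows that
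$\{w_r,p_s\}=\delta_{rs}d_rp_r$ for all $r,s$, and that $\{p_r,p_s\}=0$ if $r$ and
$s$ have the same colour $i$. In the latter case
$$\{\log y_r,\log y_s\}=d_i\,\frac{\partial\log Q_i'(w_s)}{\partial w_r}
-d_i\,\frac{\partial\log Q_i'(w_r)}{\partial w_s}=\frac{2d_i}{w_r-w_s}.$$
Finally, let $r,s$ have colours $i\neq j$. The weight space of
$f_iv_i\otimes f_jv_j$ is spanned by this vector, $f_jf_iv_i\otimes v_j$ and
$v_i\otimes f_if_jv_j$. The diagonal entry of $\Omega_{ij}$ at the first vector is
$(\lambda_i-\alpha_i,\lambda_j-\alpha_j)-(\lambda_i,\lambda_j)=(\alpha_i,\alpha_j)$.
Therefore
$$(z-u)\{P_i(z),P_j(u)\}\equiv(\alpha_i,\alpha_j)P_i(z)P_j(u)
\mod\bigl(Q_i(z),Q_j(u)\bigr),$$
and it remains to set $z=w_r$, $u=w_s$.
\end{proof}

Put $c_{rs}=(\alpha_r,\alpha_s)/(d_rd_s)$. By \eqref{brackets}, the $w_r$ and the
multivalued functions
$d_r^{-1}\log y_r+\frac12\sum_{s\neq r}c_{rs}\log(w_r-w_s)$ are Darboux coordinates.
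Hence $\Pi$ is nondegenerate on $Z_\circ$, and its inverse is the closed form
\begin{equation}
\omega=\sum_{r\in\Sigma}dw_r\wedge\theta_r,\qquad
\theta_r=\frac1{d_r}\,d\log y_r+\frac12\sum_{s\neq r}c_{rs}\,d\log(w_r-w_s).
\label{omega}
\end{equation}

\begin{theorem} Let $\g$ be any symmetrisable Kac-Moody algebra.
\begin{itemize}
\item[(i)] The form $\omega$ extends to a symplectic form on $Z^\bk$.
\item[(ii)] Every irreducible component of every fibre of $\pi$ is Lagrangian, and
$\pi$ is flat.
\end{itemize}\label{flat}
\end{theorem}
\begin{proof}
If $E$ is a prime divisor on a normal variety, with local equation $\tau$, and
$g\neq0$ is a rational function, then near a general point of $E$
\begin{equation}
d\log g=\ord_E(g)\,\frac{d\tau}{\tau}+(\text{a regular form}).\label{log}
\end{equation}
In particular, any wedge product of such forms has at most a simple pole along $E$.
\par
(i) The section $\Pi^n$ of the anticanonical bundle is regular by Proposition
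\ref{bivector}. If it vanishes somewhere, then it vanishes along a prime divisor $D$
disjoint from $Z_\circ$, and $\ord_D\omega^n\leq-1$. Normalise $Z^\bk$ in the finite
extension $\cx(w,y)$ of its function field. Let $E$ be a prime divisor over $D$, with
ramification index $e$. Then
$$\ord_E\omega^n+1=e\,(\ord_D\omega^n+1)\leq0.$$
The $w_r$ are roots of monic polynomials with regular coefficients, so they are
regular. Since $D$ misses $Z_\circ$, two of them, say $w_1$ and $w_2$, agree on $E$.
Up to a constant factor,
$$\omega^n=(w_1-w_2)\;d\log(w_1-w_2)\wedge dw_2\wedge\dots\wedge dw_n\wedge
d\log y_1\wedge\dots\wedge d\log y_n.$$
By \eqref{log} this form is regular along $E$, a contradiction. Hence $\Pi$ is
everywhere nondegenerate, and its inverse extends $\omega$.
\par
(ii) We may assume that $n>0$. Let $K$ be an irreducible component of a fibre, with
its reduced structure. Blow up $Z^\bk$ along $K$ and normalise in $\cx(w,y)$. We
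obtain a morphism $\rho:Y\to Z^\bk$ and a prime divisor $E\subset Y$ which dominates
$K$. Each $w_r$ takes a constant value $a_r$ on $E$. Since the $\theta_r$ are closed,
$$\rho^\ast\omega=d\beta,\qquad\beta=\sum_r(w_r-a_r)\theta_r.$$
By \eqref{log}, near a general point of $E$ we have $\beta=g\,d\tau+\tau\beta'$ with
$g$ and $\beta'$ regular. Thus $\beta$ is regular there and its pullback to $E$ is
zero. The pullback of $\rho^\ast\omega$ to $E$ is then zero as well. As $E\to K$ is
generically a submersion, $K$ is isotropic, and (i) gives $\dim K\leq n$. On the
other hand $\dim K\geq\dim Z^\bk-\dim\oA^\bk=n$. So $K$ is Lagrangian. A morphism of
smooth varieties whose nonempty fibres all have the expected dimension is flat.
\end{proof}

\begin{remark} In \cite[\S 14]{BFG} the irreducible components of the fibres of $\pi$
over the divisors $(z^{k_i})$ are given the structure of a crystal, under the
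assumption that $\pi$ is flat. That assumption now holds for every symmetrisable $\g$.
\end{remark}

\section{The affine closure of $Z^\bk$}

Consider now a quiver without loops, with vertex set $I$. Let $\g$ be the
corresponding Kac-Moody algebra: $d_i=1$ and, for $i\neq j$, $-(\alpha_i,\alpha_j)$
is the number of arrows joining $i$ and $j$. Let $\sM=\Spec\sA$ be the Coulomb branch
of the group $\prod GL(k_i,\cx)$ acting on the representations of the quiver of
dimension $\bk$. Put $\Lambda=\cx[\oA^\bk]=\cx[w]^\Sym$.
\par
For $r,s\in\Sigma$ write $r\sim s$ if the colours agree, and write $r\to s$ once for
each arrow from the colour of $r$ to the colour of $s$. Introduce variables $u_r$ and
set, for $\Gamma\subset\Sigma$,
$$m_\Gamma=\frac{\prod_{r\in\Gamma,\,s\notin\Gamma,\,r\to s}(w_s-w_r)}
{\prod_{r\in\Gamma,\,s\notin\Gamma,\,r\sim s}(w_r-w_s)}\;\prod_{r\in\Gamma}u_r.$$
We need the following properties of $\sA$.
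\begin{itemize}
\item[(c)] $\sA$ is a finitely generated subalgebra of $\cx(w,u)^\Sym$ and a free
$\Lambda$-module. Its Poisson bracket is, up to a conventional sign, that of the form
$\sum dw_r\wedge d\log u_r$ \cite[\S\S 5, 6]{BFN1}.

\vspace{1mm}

\item[(d)] $\sA$ is generated by $m_\Sigma^{-1}$ and by the sums
$\sum_\Gamma g_\Gamma m_\Gamma$, where $g_\Gamma\in\cx[w]$ and
$\sigma g_\Gamma=g_{\sigma\Gamma}$ for $\sigma\in\Sym$.
\end{itemize}
Statement (d) is Weekes' theorem that the dressed minuscule monopole operators
generate $\sA$ \cite{Wee}, with the formulae of \cite[Appendix A]{BFN2} and
\cite{MW}. The sums are the positive operators. In the absence of framing the negative
operators are these sums divided by $m_\Sigma$.
\par
We identify $\cx(w,u)^\Sym$ with the function field of $Z^\bk$ by setting
$y_r=m_{\{r\}}$. Then
\begin{equation}
m_\Gamma=\pm\prod_{r\in\Gamma}y_r\prod_{\{r,s\}\subset\Gamma,\,r\neq s}
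(w_r-w_s)^{(\alpha_r,\alpha_s)},\label{mGamma}
\end{equation}
and the two symplectic forms agree, since
$$\omega-\sum_rdw_r\wedge d\log u_r
=\frac12\sum_{r\to s}d(w_r-w_s)\wedge d\log(w_r-w_s)=0.$$

We first treat two points of different colours. If these are joined by several
arrows, the target $\sB$ is already infinite-dimensional.

\begin{lemma} Let $\Sigma=\{1,2\}$, with colours $i\neq j$, and let
$m=-(\alpha_i,\alpha_j)$. Then $\cx[Z^\bk]$ is the coordinate ring of
$$Y=\bigl\{(w_1,w_2,y_1,y_2,t)\in\cx^4\times\cx^\ast\,;\;
y_1y_2=t(w_1-w_2)^m\bigr\}.$$\label{two}
\end{lemma}
\begin{proof}
The functions $w_1,w_2$, $y_1=P_i$ and $y_2=P_j$ are regular on $Z^\bk$. Put
$w=w_1-w_2$ and $t=y_1y_2/w^m$. Formula \eqref{omega} becomes
\begin{equation}
\omega=dw\wedge d\log y_1+dw_2\wedge d\log t.\label{omega2}
\end{equation}
Let $D$ be a component of the divisor $\{w=0\}$ in $Z^\bk$. By \eqref{log} the first
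term is regular along $D$. By Theorem \ref{flat}, $\omega$ is regular and $w_2$ is not
constant on $D$. Applying \eqref{log} to the second term gives $\ord_D(t)=0$. Hence
$t$ is invertible, and we have a morphism $\psi:Z^\bk\to Y$, which is an isomorphism
over $\{w\neq0\}$.
\par
The open subset $Y'\subset Y$ where $(y_1,y_2)\neq(0,0)$ is smooth, and its complement
has codimension at least two. So the hypersurface $Y$ is normal. By \eqref{omega2} and
its analogue for $y_2$, the form $\omega$ is regular on $Y'$. Since it is
nondegenerate on $Z^\bk$, the birational morphism $\psi$ is \'etale over $Y'$, and
hence $\psi^{-1}(Y')\to Y'$ is an open embedding. If its image meets every component
of $\{w=0\}$, then
$$\cx[Y]\subset\cx[Z^\bk]\subset\cx[\psi^{-1}(Y')]=\cx[Y].$$
By symmetry, it is therefore enough to find a based map with $w=0$ and $y_1\neq0$.
\par
Take $g(z)=\exp(z^{-1}f_i)\exp(z^{m-1}f_j)$. It fixes $v_l$ for $l\neq i,j$. The
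vector $f_jv_j$ is killed by $e_i$ and has $h_i$-weight $m$, so that
$$zg(z)v_i=zv_i+f_iv_i,\qquad
zg(z)v_j=zv_j+\sum_{q=0}^m\frac{z^{m-q}}{q!}\,f_i^qf_jv_j,$$
with $f_i^mf_jv_j\neq0$. These polynomials have no zeros. The factorisation
\eqref{birkhoff} yields a based map with $Q_i=Q_j=z$ and $P_i/Q_i=1/z$, as required.
\end{proof}

\begin{theorem} For any quiver without loops and any $\bk$, we have $\cx[Z^\bk]=\sA$
as Poisson algebras. The resulting morphism $Z^\bk\to\sM$ is an open embedding, whose
complement has codimension at least two and consists of the points at which some
$F_i(z)$ has a zero.\label{coulomb}
\end{theorem}
\begin{proof}
Let $\oA'\subset\oA^\bk$ be the open set of divisors for which at most one pair of
the $w_r$ coincides. Its complement has codimension at least two. Since $\sA$ is free
over $\Lambda$, it is the intersection of its localisations at the points of $\oA'$.
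The same is true of $\cx[Z^\bk]$: by Theorem \ref{flat} the complement of
$\pi^{-1}(\oA')$ in the smooth variety $Z^\bk$ has codimension at least two. It
suffices to compare these localisations.
\par
Let $x\in\cx^\Sigma$ lie over a point of $\oA'$. Let $\Sym_x$ be its stabiliser and
$\Lambda_x$ the local ring of $\cx^\Sigma/\Sym_x$ at $x$. This is an \'etale,
faithfully flat extension of the corresponding local ring of $\oA^\bk$. We may
therefore compare $\sA\otimes_\Lambda\Lambda_x$ and
$\cx[Z^\bk]\otimes_\Lambda\Lambda_x$ inside $\cx(w,y)^{\Sym_x}$.
\par
The $\Sym$-module $\cx[w]\otimes_\Lambda\Lambda_x$ is induced from the
$\Sym_x$-module of functions regular at $x$. Hence, by (d),
$\sA\otimes_\Lambda\Lambda_x$ is generated by $m_\Sigma^{-1}$ and the sums
$\sum g_\Gamma m_\Gamma$, where now $(g_\Gamma)$ is any $\Sym_x$-equivariant family
of functions regular at $x$. If the coordinates of $x$ are distinct, then by
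\eqref{mGamma} both algebras are $\Lambda_x[y_r^{\pm1}]$.
\par
Suppose that $w_1=w_2$ at $x$. By \eqref{mGamma}, $m_\Gamma$ is the product of
$m_{\Gamma\cap\{1,2\}}$, of the remaining $y_r$ with $r\in\Gamma$, and of a function
of $w$ invertible at $x$. Thus $\sA\otimes_\Lambda\Lambda_x$ is generated over
$\Lambda_x$ by the $y_r^{\pm1}$, $r\neq1,2$, together with
\begin{align*}
&y_1,\quad y_2,\quad\bigl(y_1y_2(w_1-w_2)^{(\alpha_1,\alpha_2)}\bigr)^{\pm1}
&&\text{if the colours differ,}\\
&y_1+y_2,\quad w_2y_1+w_1y_2,\quad\bigl(y_1y_2(w_1-w_2)^2\bigr)^{\pm1}
&&\text{if the colours agree.}
\end{align*}
By (b) and flat base change, $\cx[Z^\bk]\otimes_\Lambda\Lambda_x$ is generated over
$\Lambda_x$ by the same $y_r^{\pm1}$ and by the functions on the space of based maps
attached to $\{1,2\}$. For different colours Lemma \ref{two} gives the first list.
For equal colours that space consists of coprime pairs $(P,Q)$ with
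$P/Q=y_1/(z-w_1)+y_2/(z-w_2)$ generically. The second list consists, up to signs, of
the coefficients of $P$, the resultant of $P$ and $Q$, and its inverse. This proves
that $\cx[Z^\bk]=\sA$. The Poisson brackets have already been compared.
\par
By (a), $Z^\bk$ is quasi-affine, so it is open in $\Spec\cx[Z^\bk]=\sM$. The variety
$\sM$ is normal, because $Z^\bk$ is. If the complement contained a prime divisor $D$,
then some section of $\sO(D)$ would be regular on $Z^\bk$ but not on $\sM$. Finally,
on the open subset of $\sM$ where no $F_i$ has a zero, the $F_i$ define a morphism to
$Z^\bk$ which is the identity on $Z^\bk$. So this open subset is $Z^\bk$.
\end{proof}

Suppose now that the quiver has a framing $(l_i)$, and let $\sM'$ be its Coulomb
branch. These are the Kac-Moody affine Grassmannian slices of \cite{BFN2,MW}. Add a
vertex $\star$ joined to each $i$ by $l_i$ arrows, put $k_\star=1$, and let $Z$ be
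the space of based maps for the enlarged quiver.

\begin{corollary} $\sM'$ is the affine closure of the symplectic manifold
$\{w_\star=0,\ m_\Sigma=1\}\subset Z$, which embeds in $\sM'$ with complement of
codimension at least two.\label{framed}
\end{corollary}
\begin{proof}
The enlarged gauge group is the product of the original one and of the scalars, and
the scalars act trivially. Its Coulomb branch is therefore
$\sM'\times\cx\times\cx^\ast$, with birational coordinates $w_r-w_\star$, $u_r$
($r\neq\star$) on the first factor, and coordinates $w_\star$, $m_\Sigma$ on the other
two. Translations of $z$ and the one-parameter subgroup of the maximal torus which
rescales only $y_\star$ preserve $Z$. They act trivially on $\sM'$ and transitively on
$\cx\times\cx^\ast$. Hence $Z$ is the product of $\cx\times\cx^\ast$ and an open subset
of $\sM'$, and Theorem \ref{coulomb} applies.
\end{proof}

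\begin{remark} It follows that $\cx[Z^\bk]$ is finitely generated for every symmetric
Kac-Moody algebra, and, by \cite{Bel}, that its spectrum has symplectic singularities.
\end{remark}

\begin{remark} The coefficients of the $F_i$ do not suffice to describe $\sM$ beyond
finite type. Under the action $F_i(z)\mapsto t^{k_i}F_i(z/t)$ the nonconstant
coefficients have positive weights, while the $w_r$ and $y_r$ have weight $1$. By
\eqref{mGamma}, $m_\Sigma$ has weight $\frac12(\alpha,\alpha)$, where
$\alpha=\sum k_i\alpha_i$. If $\alpha\neq0$ and $(\alpha,\alpha)\leq0$, this positive
monopole operator is not even integral over the ring of functions on quasi-maps. So
the comparison has to be made with maps, and not with quasi-maps as in finite type.
\label{scaling}
\end{remark}

\begin{remark} We do not know whether $Z^\bk$ is always the whole smooth locus of
$\sM$. For the singularities of $\sM$ see \cite{Web}.
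\end{remark}

\section{The case of a star-shaped diagram}

Fix $b\geq1$ and $k\geq2$. Let $\g$ correspond to the diagram with a central vertex
$0$ and $b$ legs, where the $l$-th leg is a chain $(l,1),\dots,(l,k-1)$ with $(l,1)$
joined to $0$. We take $k_0=k$ and $k_{(l,s)}=k-s$, and write $Z=Z^\bk$. Thus
$\dim Z=2k+bk(k-1)$.
\par
Grade $\n_-$ and the $V_i$ by {\em depth}, i.e.\ by the number of factors $f_0$. Let
$L=SL(k,\cx)^b\times\cx^\ast$, where the first factor comes from the legs and the
second acts with weight equal to the depth. The depth one part $\n^1$ of $\n_-$ is the
irreducible $L$-module with highest weight vector $f_0$, so that
$$\n^1\simeq\n^1v_0\simeq(\cx^k)^{\otimes b}.$$
On this space $L$ acts by the same transformations as $GL(k,\cx)^b$, and the orbit of
$f_0$ is the manifold $S$ of rank one tensors.
\par
Let $\sG\subset\oP(\hat V_0)$ be the partial flag scheme attached to the vertex $0$
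\cite[\S 2]{BFG}; we call it the Grassmannian of $\g$. For $j=(l,k-1)$, the depth zero
part of $V_j$ is the dual of the $l$-th copy of $\cx^k$. Its translates form a
subbundle $\sE_l$ of rank $k$ in the trivial bundle over $\sG$ with fibre $\hat V_j$.
The fibre of $\sB\to\sG$ is the flag manifold of $L$, and $\sB$ is the bundle of
complete flags in $\sE_1,\dots,\sE_b$.
\par
Let $\Rat_k(\sG)$ be the scheme of based maps $\phi:\oP^1\to\sG$ of degree $k$. The
group $L$ fixes the base point, and so it acts on $\Rat_k(\sG)$. We call $\phi$
{\em full} if $\phi^\ast\sE_l\simeq\sO(-1)^{\oplus k}$ for all $l$. This is an open
and $L$-invariant condition.

\begin{lemma} The projection $\sB\to\sG$ identifies $Z$ with the set of full maps in
$\Rat_k(\sG)$. The form $\omega$ is $L$-invariant.\label{full}
\end{lemma}
\begin{proof}
A based lift of $\phi$ to $\sB$ is a collection of complete flags of subbundles in the
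$\phi^\ast\sE_l$, with prescribed values at infinity. On the span of the $h_i$, the
weights of the fibre of $\sE_l$ at the base point are
$\lambda_{(l,s)}-\lambda_{(l,s+1)}$, $0\leq s<k$, where $(l,0)=0$ and
$\lambda_{(l,k)}=0$. Hence the lift has degree $\bk$ precisely when all successive
quotients of the flags have degree $-1$. Such flags exist if and only if $\phi$ is
full. They are then the constant flags in the trivial bundles $\phi^\ast\sE_l(1)$, and
are determined, also in families, by their values at infinity.
\par
In particular, the coefficients of $F_0$ alone embed $Z$. The bracket \eqref{rmatrix}
with $i=j=0$ is $L$-invariant, since $\Omega_{00}$ commutes with $L$.
\end{proof}

\subsection{The transverse Hilbert scheme}

Let $H$ be the transverse Hilbert scheme of $k$ points in $\cx\times S$. Its points
are the pairs $(Q,P)$, where $Q$ is monic of degree $k$ and $P$ is a
$(\cx^k)^{\otimes b}$-valued polynomial of degree less than $k$ which maps the scheme
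$\{Q=0\}$ to $S$. Thus $H$ is closed in the variety of pairs without a common zero,
and at each of its points
$$P\equiv x_1\otimes\dots\otimes x_b\mod Q$$
for some $\cx^k$-valued polynomials $x_l$ of degree less than $k$.
\par
By \cite[Theorem 3.1]{Bie}, $U^b_k$ is the open subset of $H$ on which the matrices
$g_l$ of coefficients of the $x_l$ are invertible. We take the Kostant slice to
consist of companion matrices $X$, defined by
$z(1,z,\dots,z^{k-1})^T\equiv X(1,z,\dots,z^{k-1})^T$ modulo $Q$. The symplectic form
of $U^b_k$ is then, up to a conventional constant,
$$\omega_U=\sum_{l=1}^bd\tr\bigl(Xg_l^{-1}dg_l\bigr).$$
For $\phi\in\Rat_k(\sG)$ write
$$F_0(z)=Q(z)v_0+P(z)+(\text{vectors of depth}\geq2),$$
and put $\psi(\phi)=(Q,P)$. Let $Z^{\rm reg}\subset Z$ be the open subset on which $Q$
and $P$ have no common zero.

\begin{theorem}
\begin{itemize}
\item[(i)] $\psi$ is an $L$-equivariant symplectic isomorphism from $Z^{\rm reg}$ to
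$U^b_k$.
\item[(ii)] $W^b_k$ is the affine closure of the space $Z$ of full based maps
$\oP^1\to\sG$ of degree $k$. There are open embeddings
$U^b_k\subset Z\subset W^b_k$, with complements of codimension at least two.
\end{itemize}\label{star}
\end{theorem}
\begin{proof}
We first construct local inverses of $\psi$. Given nonzero linear forms
$\eta=(\eta_1,\dots,\eta_b)$ on $\cx^k$, let $H_\eta\subset H$ be the open subset
where $p=(\eta_1\otimes\dots\otimes\eta_b)(P)$ is prime to $Q$. These subsets cover
$H$. On $H_\eta$ there are unique $x_l$ of degree less than $k$ such that
$\eta_l(x_l)=1$ and $P$ is congruent modulo $Q$ to
$$\tilde P(z)=p(z)\,x_1(z)\otimes\dots\otimes x_b(z).$$
The coordinates $Q,p,x_l$ identify $H_\eta$ with an open subset of an affine space of
dimension $\dim Z$, in which $U^b_k\cap H_\eta$ is dense.
\par
View $\tilde P(z)$ as an element of $\n^1$, and let $g=\exp(\tilde P/Q)$. The nonzero
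values of $\tilde P$ are conjugate to $f_0$, and $f_0^2v_0=0$. Hence
$Qgv_0=Qv_0+\tilde Pv_0$, which has no zeros. In \eqref{birkhoff} both factors of $g$
lie in the subgroup of $N$ of positive depth. So $\gamma$ is a based map to $\sG$ of
degree $k$, and the depth one part of $Q\gamma v_0$ is congruent to $\tilde P$ modulo
$Q$. We obtain a morphism $\sigma_\eta:H_\eta\to\Rat_k(\sG)$ with
$\psi\sigma_\eta={\rm id}$.
\par
Let us compute $\phi^\ast\sE_l$ for $\phi=\sigma_\eta(Q,P)$. On the depth zero part
$(\cx^k)^\ast$ of $V_{(l,k-1)}$, the operator $e_0$ vanishes, and $h_0$ has eigenvalue
$1$ on the lowest weight vector and $0$ on the others. Hence $f_0^2$ vanishes there,
and $f_0$ has rank one, its kernel being the annihilator of the highest weight vector
of $\cx^k$. By $L$-equivariance,
$$g\xi=\xi+\frac{p\,\langle\xi,x_l\rangle}{Q}\,v(z),\qquad\xi\in(\cx^k)^\ast,$$
where $v(z)$ is a vector-valued polynomial of depth one without zeros. Since $g_+$ is
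regular on $\cx$ and $\gamma$ is regular at infinity, projection to depth zero gives
$$\phi^\ast\sE_l\simeq\bigl\{\xi\in\sO\otimes(\cx^k)^\ast\,;\;
\langle\xi,x_l\rangle\equiv0\bmod Q\bigr\}.$$
This bundle has degree $-k$. It is $\sO(-1)^{\oplus k}$ if and only if it has no
sections, i.e.\ if and only if the coefficients of $x_l$ span $\cx^k$. Therefore
$\sigma_\eta(Q,P)$ is full precisely when $(Q,P)\in U^b_k$.
\par
Since $Z$ is irreducible and $\sigma_\eta$ is injective, comparing dimensions shows
that $\sigma_\eta(U^b_k\cap H_\eta)$ is dense in $Z$. Consequently
$\psi(Z^{\rm reg})\subset H$, and $\sigma_\eta\psi={\rm id}$ on
$Z\cap\psi^{-1}(H_\eta)$. It follows that $\psi$ maps $Z^{\rm reg}$ isomorphically
onto $U^b_k$. Equivariance is clear.
\par
We now show that $\delta=\omega-\omega_U$ vanishes. It is a closed, regular and
$GL(k,\cx)^b$-invariant form on $U^b_k$. It has weight $1$ for the action
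$(Q,P)\mapsto\bigl(t^kQ(z/t),P(z/t)\bigr)$. For $\omega$ this follows from
\eqref{omega}, since the action differs from that of Remark \ref{scaling} by elements
of $L$. For $\omega_U$ it holds because the action is $g_l\mapsto g_lC^{-1}$,
$X\mapsto tCXC^{-1}$, with $C={\rm diag}(1,t,\dots,t^{k-1})$.
\par
Suppose that $Q$ has distinct roots $w_1,\dots,w_k$. Let $D$ be the diagonal matrix
with these entries and $g_l'$ the matrix with columns $x_l(w_r)$. Then
$\tr(Xg_l^{-1}dg_l)$ differs from $\tr\bigl(D(g_l')^{-1}dg_l'\bigr)$ by a form in $D$
alone. Rescaling the $r$-th column of any $g_l'$ induces the vector field which
rescales $P(w_r)$, and the contraction of $\omega_U$ with this field is $-dw_r$. The
same is true of $\omega$. Indeed, by \eqref{brackets} the identity
$\{w_r,P(w_s)\}=\delta_{rs}P(w_s)$ holds for the coefficient of $f_0v_0$, and hence,
by $L$-invariance, for all coefficients.
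\par
Thus $\delta$ comes from a closed invariant form on $(GL(k,\cx)/T)^b\times\{D\}$,
where $T$ is the diagonal torus. The first factor has no invariant $1$-forms, so
$\delta$ is the sum of a form in $D$ and of a family of invariant $2$-forms on the
first factor. This family is independent of $D$, because $\delta$ is closed. It is
then zero, because it has weight $1$ and the action fixes the $g_l'$. Hence $\delta$ is
pulled back from the space of polynomials $Q$. It is regular on that space, as one
sees by restricting to the section $g_1=\dots=g_b=1$. The coefficients of $Q$ have
weights $1,\dots,k$, so a regular $2$-form of weight $1$ is zero. This proves (i).
\par
For (ii), let $\phi\in Z$ lie over the set $\oA'$ from the proof of Theorem
\ref{coulomb}, and let $c$ be a root of $Q$. The factor of $\phi$ at $c$, in the sense
of (b), involves the colour $0$ and at most one other colour. It belongs to a
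subdiagram of type $A_1$, $A_1\times A_1$ or $A_2$, for which $v_0$ generates a module
contained in depth $\leq1$. Hence $F_0(c)$ is an $N$-translate of a nonzero vector of
depth $\leq1$. As $N$ acts invertibly on the quotient of $\hat V_0$ by the vectors of
depth $\geq2$, and $Q(c)=0$, we get $P(c)\neq0$. So
$\pi^{-1}(\oA')\subset Z^{\rm reg}$, and by Theorem \ref{flat} the complement of
$Z^{\rm reg}$ has codimension at least two. Therefore $\cx[U^b_k]=\cx[Z]$, and (ii)
follows from Theorem \ref{coulomb}.
\end{proof}

\begin{example} For $b=1$ we have $\sG=\oP^k$, and a map is full if its image lies in
no hyperplane. For $b=2$ we have $\sG=\Gr_k(\cx^{2k})$. These are the two descriptions
noted in \cite{Bie}. For $b=3$ the algebra $\g$ has type $D_4$ if $k=2$, affine type
$E_6$ if $k=3$, and indefinite type if $k\geq4$. In charge $2$ the sequence of gauge
groups $SU(3),SU(4)$ thus continues with $Spin(8)$, in place of the $SU(5)$ suggested
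in \cite[Remark 3.3]{Bie}. In higher charge the third group is infinite-dimensional.
\end{example}

\begin{remark} An outgoing boundary circle replaces one factor $\cx^k$ by its dual.
The manifolds $U^{b,b'}_k$ of \cite{Bie} are therefore covered by Theorem \ref{star}
for the star with $b+b'$ legs.
\end{remark}

\end{document}
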